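\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lem}{Lemma}
\newtheorem{tem}{Theorem}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{All Schottky groups of dimension at most one half\\ are classical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Schottky group of any genus, acting on a hyperbolic space of any
dimension, is classical if its limit set has Hausdorff dimension at most $1/2$.
This constant is best possible: in each genus $g\geq2$, every number strictly
between $1/2$ and $1$ is the dimension of a nonclassical Schottky group of
M\"obius transformations. The criterion that we use also contains Button's
theorem that Fuchsian Schottky groups are classical.
\end{abstract}

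\section{Introduction}

By a Schottky group of genus $g$ we mean a convex cocompact group $G$ of
isometries of hyperbolic space $\HH^N$ which is free of rank $g$. We always
assume that $g\geq2$. For subgroups of $PSL(2,\CC)$ this agrees with the usual
definition by $2g$ disjoint Jordan curves \cite{Mas}. The group is
\emph{classical} if it has generators $A_1,\ldots,A_g$ and there are $2g$ disjoint
closed round balls $D_i,D_i'$ in the sphere at infinity such that $A_i$ takes the
complement of $D_i$ onto the interior of $D_i'$. We write $\delta(G)$ for the
critical exponent of a discrete group $G$, that is, the infimum of those $s$ for
which $\sum_{\gamma\in G}e^{-s\,d(o,\gamma o)}$ converges. For a Schottky group
this is the Hausdorff dimension of the limit set $\Lambda$ \cite{Sul}, and we
call it the dimension of $G$.

Marden \cite{Mar} proved that nonclassical Schottky groups exist, and Yamamoto
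\cite{Yam} wrote one down. Doyle \cite{Doy} showed that the dimension of a
classical Schottky group in $PSL(2,\CC)$ is bounded away from $2$. In the other
direction, Button \cite{But} proved that every Fuchsian Schottky group is
classical. These groups have dimension less than $1$, and Kapovich
\cite[Problem 1.6]{Kap} asked whether every finitely generated Kleinian group with
$\delta<1$ is geometrically finite and of classical Schottky type. Geometric
finiteness has recently been established \cite{LW,H26a}. As to being classical,
Hou gave an unspecified positive bound on the dimension which suffices in
$PSL(2,\CC)$, first in genus two \cite{H10} and then in every genus \cite{H13}.
In \cite[Theorem 1.1]{H16} he states that dimension less than $1$ suffices there.
For general $N$, the best bounds that we know of are in \cite{H26b}. They are $1/3$ in
genus two and
\[
\frac{1}{2000\,(3g-3)\,[203(6g-1)]^{3g-3}}
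\]
in genus $g$.

In this paper we find the exact threshold, which turns out to be $1/2$ for every
$g\geq2$ and every $N\geq3$. Our results are as follows.

\medskip
({\bf 1})\quad Every Schottky group with $\delta\leq1/2$ is classical. More
generally, every finitely generated, torsion-free, non-elementary discrete group
of isometries of $\HH^N$ with $\delta\leq 1/2$ is a classical Schottky group.

\medskip
({\bf 2})\quad For every $g\geq2$ and every $d$ with $1/2<d<1$, there is a
Schottky group of genus $g$ and dimension $d$ in $PSL(2,\CC)$ which is not
classical on any generating set.

\medskip
({\bf 3})\quad A Schottky group acting on $\HH^N$ is classical, whatever its
dimension, if there is a $1$--Lipschitz map $\HH^N\to\HH^2$ which is equivariant
for an isomorphism onto a Fuchsian Schottky group.

\medskip
Statements (1) and (3) come from a single criterion, and Button's theorem is the
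case of (3) in which the map is the identity of $\HH^2$. Statement (2) answers
the second part of Kapovich's question in the negative. It also shows that
\cite[Theorem 1.1]{H16} is false as stated. That theorem is used in \cite{H16} to
deduce that every closed Riemann surface has a classical Schottky
uniformization; we make no claim about the latter assertion itself.

Several ingredients are borrowed. Extremal carrier graphs go back to White
\cite{Whi}, and Hou \cite{H26b} obtains his bound in genus $g$ from a shortest
carrier graph and a system of balls indexed by a tree. Our estimates of measures
are of the kind introduced by Culler and Shalen \cite{CS}. The idea of weighting
the centre of a spherical cap by the sine of its radius is taken from Jiang and
Polyanskii \cite{JP}. The new ingredient in (1) and (3) is the functional which
we maximize in place of minimizing length.

\section{Proof of Main Theorem}

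Let $G$ be a Schottky group and let $M=\HH^N/G$. A \emph{carrier graph} is a
finite connected graph $X$, with all vertices of valence at least three,
together with a map $f\colon X\to M$ which induces an isomorphism of fundamental
groups and sends each edge at constant speed to a geodesic arc, possibly of
length zero. Only finitely many abstract graphs $X$ can occur. The map $f$ lifts
to an equivariant map $\tilde f\colon T\to\HH^N$, where $T$ is the tree covering
$X$. An oriented edge $e$ runs from $e_-$ to $e_+$, its reverse is $\bar e$, and the
length of its image is $\ell_e$. We write $E_v$ for the set of oriented edges with
$e_-=v$, so a loop at $v$ contributes two elements. A \emph{weight} is a function
$\psi\geq0$ on the vertices of $X$ which is not identically zero.

The plan is to attach to each oriented edge $e$ of $T$ a cap in the sphere at
infinity, which is seen from $\tilde f(e_-)$ to be centred on the direction of $e$ and
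to have some angular radius $r_e$. We need the caps at each vertex to be disjoint,
and we need the caps of $e$ and $\bar e$ to cover the sphere. We shall define a
functional of weighted carrier graphs, depending on a parameter $k$ which
rescales all lengths. There is a critical value $\kappa$ of this parameter, and a
graph which is extremal for that value supplies the radii. The caps at a vertex
are then disjoint, because if two of them overlapped we could improve the graph
by merging the beginnings of their edges. The covering property holds if
$\kappa<1$, and the dimension of $G$ enters only through the inequality
$\kappa<2\delta(G)$.

\begin{tem}\label{main}
If $G$ is a Schottky group of isometries of $\HH^N$ with $\delta(G)\leq1/2$, then
$G$ is classical.
\end{tem}

Let $\Pi(h)=2\arctan e^{-h}$ be the angle of parallelism. It decreases from $\pi$
to $0$ on $[-\infty,\infty]$, and
\[
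\Pi(-h)=\pi-\Pi(h),\qquad \Pi'(h)=-\frac1{\cosh h}=-\sin\Pi(h).
\]
For $x,x',L\geq0$ put
\[
W(x,x',L)=\min_{-\infty\leq h\leq\infty}\big(x\,\Pi(h)+x'\,\Pi(L-h)\big).
\]
This function is continuous and non-negative. It is symmetric, non-decreasing
and homogeneous of degree one in $x$ and $x'$, and it is non-increasing in $L$.

\begin{lem}\label{W}
{\rm(a)} We have $W\leq(x+x')\Pi(L/2)$ and $W\leq\pi\min(x,x')$. If
$x'\leq e^{-L}x$ then $W=\pi x'$.

{\rm(b)} Suppose that $x,x',L>0$. Then the minimum is attained at exactly one $h$.
If this $h$ is $+\infty$ then $x'<x$. A finite $h$ is the minimizer if and only if
$x/\cosh h=x'/\cosh(L-h)$.

{\rm(c)} The function $W$ is continuously differentiable where $x,x',L>0$. If $h$ is
the minimizer, $r=\Pi(h)$ and $r'=\Pi(L-h)$, then
\[
\frac{\partial W}{\partial x}=r,\qquad \frac{\partial W}{\partial x'}=r',\qquad
\frac{\partial W}{\partial L}=-x\sin r=-x'\sin r'.
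\]
\end{lem}

\begin{proof}
The upper bounds come from $h=L/2$ and $h=\pm\infty$. The derivative in $h$ of the
expression being minimized has the sign of $x'u(h)-x$, where
$u(h)=\cosh h/\cosh(L-h)$. We always have $u\leq e^L$, and for $L>0$ the function $u$
increases strictly from $e^{-L}$ to $e^L$. This gives the rest of (a), and (b).

The expression and its partial derivatives in $x,x',L$ are jointly continuous, $h$
ranges over a compact set, and the minimizer is unique. So we may differentiate the
minimum with $h$ held fixed (the envelope theorem), which gives (c). The two
formulas for $\partial W/\partial L$ agree by (b) when $h$ is finite, and both vanish
otherwise.
\end{proof}

For $k>0$ and a weighted carrier graph we now define
\[
Q_k(X,\psi)=\sum_{e}W\big(\psi(e_-),\psi(e_+),k\ell_e\big)-\pi\sum_v\psi(v),
\]
where the first sum is over the unoriented edges of $X$. This is continuous and
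non-increasing in $k$. Let $\kappa=\kappa(G)$ be the supremum of those $k$ for which
$Q_k(X,\psi)\geq0$ for some weighted carrier graph. If $\psi\equiv1$ then
$Q_k\to\pi(g-1)$ as $k\to0$, so $\kappa>0$. Upper bounds for $\kappa$ come from the
next lemma.

\begin{lem}\label{dual}
Suppose that the oriented edges of a carrier graph $X$ are given angles
$\rho_e\in(0,\pi)$ such that
\[
\tan\frac{\rho_e}2\,\tan\frac{\rho_{\bar e}}2\geq e^{-k\ell_e}\ \text{ for all }e,
\qquad \sum_{e\in E_v}\rho_e<\pi\ \text{ for all }v.
\]
Then $Q_k(X,\psi)<0$ for every weight $\psi$.
\end{lem}

\begin{proof}
If $\Pi(h)=\rho_e$ then the first condition says that
$\Pi(k\ell_e-h)\leq\rho_{\bar e}$. Hence the term of $e$ in $Q_k$ is at most
$\psi(e_-)\rho_e+\psi(e_+)\rho_{\bar e}$, and
$Q_k\leq\sum_v\psi(v)\big(\sum_{e\in E_v}\rho_e-\pi\big)<0$.
\end{proof}

\begin{lem}\label{PS}
If $k\geq2\delta(G)$ then $Q_k(X,\psi)<0$ for every weighted carrier graph.
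\end{lem}

\begin{proof}
Write $\delta=\delta(G)$. The Patterson--Sullivan measures \cite{Sul} form an
equivariant family $(\mu_y)_{y\in\HH^N}$ of finite measures, each with support
$\Lambda$, such that $\mu_y\leq e^{\delta d(y,y')}\mu_{y'}$ for all $y,y'$. We abbreviate
$\mu_{\tilde f(v)}$ to $\mu_v$. As $G$ is convex cocompact, $\tilde f$ induces an
equivariant homeomorphism from the space of ends of $T$ onto $\Lambda$. For an
oriented edge $e$ of $T$, let $\Lambda_e$ be the image of the set of ends lying beyond
$e$. This set is non-empty and open in $\Lambda$, and its complement is $\Lambda_{\bar e}$.

If $e$ runs from $v$ to $w$, put $a_e=\mu_v(\Lambda_e)/\mu_v(\Lambda)\in(0,1)$ and
$\rho_e=2\theta(a_e)$, where $\theta(a)=\arctan\big(a/(1-a)\big)$. These numbers are
invariant under $G$, so they are defined on $X$, and
\[
\tan\frac{\rho_e}2\,\tan\frac{\rho_{\bar e}}2
=\frac{\mu_v(\Lambda_e)}{\mu_v(\Lambda_{\bar e})}\cdot
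\frac{\mu_w(\Lambda_{\bar e})}{\mu_w(\Lambda_e)}\geq e^{-2\delta\ell_e}\geq e^{-k\ell_e}.
\]
Now $\theta(a)$ is the argument of $(1-a)+ia$. If $a,b>0$ and $a+b<1$, it follows
that $\theta(a)+\theta(b)$ is the argument of $(1-a-b)+i(a+b-2ab)$, which is less than
$\theta(a+b)$. Also $\theta(a)+\theta(1-a)=\pi/2$. At each vertex there are at least
three numbers $a_e$, and their sum is $1$. Therefore
$\sum_{e\in E_v}\theta(a_e)<\pi/2$, and Lemma \ref{dual} applies.
\end{proof}

In particular $\kappa$ is finite. By continuity in $k$, we have
\begin{equation}\label{max}
Q_\kappa(X,\psi)\leq0\quad\text{for every weighted carrier graph.}
\end{equation}

\begin{lem}\label{exist}
There is a weighted carrier graph with $Q_\kappa(X,\psi)=0$ in which all weights and
all edge lengths are positive.
\end{lem}

\begin{proof}
Take $k_n\to\kappa$ and weighted carrier graphs $(X,f_n,\psi_n)$ with $Q_{k_n}\geq0$
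and $\max\psi_n=1$. After passing to a subsequence we may assume that $X$ is
independent of $n$, that $\psi_n\to\psi$, and that the length of each edge converges in
$[0,\infty]$. Delete the edges whose lengths tend to infinity. By Lemma \ref{W}(a),
their terms in $Q_{k_n}$ tend to zero. For a component $Y$ of what remains, let
$q(Y)$ be the limit of the sum of the terms belonging to the edges and vertices of
$Y$. Then $\sum_Yq(Y)\geq0$, and $q(Y)=0$ if $\psi$ vanishes on $Y$. So there is a
component $Y$ with $q(Y)\geq0$ which contains a vertex $v$ with $\psi(v)>0$.

If $Y$ were a tree, we could bound the term of each edge by $\pi$ times the weight
of its endpoint further from $v$, and we would get $q(Y)\leq-\pi\psi(v)<0$. So $Y$
contains a cycle. Thus $f_n(Y)$ has bounded length and contains an essential loop.
Since $G$ is convex cocompact, all essential loops of bounded length lie in a
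compact subset of $M$. Hence a subsequence of $f_n|_Y$ converges uniformly to a map
$f\colon Y\to M$ which is geodesic on edges, with the limiting lengths.

For large $n$ the maps $f$ and $f_n|_Y$ are homotopic. So $f$ extends to a map
$X\to M$ homotopic to $f_n$, and on straightening the other edges we obtain a
carrier graph. Give it the weight which equals $\psi$ on $Y$ and is zero elsewhere.
Then $Q_\kappa\geq q(Y)\geq0$.

Next suppose that some edge $e$ has $\psi(e_-)>0$ and $\psi(e_+)=0$. Raise $\psi(e_+)$ to
$e^{-\kappa\ell_e}\psi(e_-)$. By Lemma \ref{W}(a), the term of $e$ gains exactly what the
term of the vertex $e_+$ loses, and no other term decreases. By repeating this we
make all weights positive.

Finally, an edge of length zero is not a loop, because $f$ is injective on
fundamental groups. Contract it, and give the new vertex the larger of the two
weights. We lose the edge term $\pi\min(\psi(e_-),\psi(e_+))$, we gain the same amount
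from the vertex terms, and no other term decreases. By repeating this we make all
lengths positive. We still have $Q_\kappa\geq0$, so $Q_\kappa=0$ by \eqref{max}.
\end{proof}

We fix a graph as in Lemma \ref{exist}. By \eqref{max} it maximizes $Q_\kappa$.

\begin{lem}\label{angles}
There are angles $r_e\in(0,\pi)$, one for each oriented edge of $X$, such that
\begin{equation}\label{prod}
\tan\frac{r_e}2\,\tan\frac{r_{\bar e}}2=e^{-\kappa\ell_e},
\end{equation}
and such that the images of any two distinct edges $e,e'\in E_v$ leave $f(v)$ at an
angle of at least $r_e+r_{e'}$.
\end{lem}

\begin{proof}
Let $h_e$ be the minimizer in $W(\psi(e_-),\psi(e_+),\kappa\ell_e)$ and put
$r_e=\Pi(h_e)$. Note that $h_{\bar e}=\kappa\ell_e-h_e$. Varying $\psi(v)$ and using Lemma
\ref{W}(c), we find that
\begin{equation}\label{sum}
\sum_{e\in E_v}r_e=\pi .
\end{equation}
Suppose that $h_e=+\infty$ for some $e$. Then $\psi(e_+)<\psi(e_-)$ and $r_{\bar e}=\pi$.
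By \eqref{sum}, every edge $e'\neq\bar e$ which starts at $e_+$ has $r_{e'}=0$, that is,
$h_{e'}=+\infty$. Continuing in this way gives an infinite path along which $\psi$
strictly decreases, which is impossible in a finite graph. So every $h_e$ is
finite. Thus $0<r_e<\pi$, and \eqref{prod} holds.

Let $u_e$ be the unit tangent vector to $f(e)$ at its initial point. If we move that
point a distance $t$ in the direction of a unit vector $\nu$, then $\ell_e$ changes by
$-t\langle u_e,\nu\rangle+o(t)$. So the term of $e$ in $Q_\kappa$ changes by
\begin{equation}\label{move}
\kappa t\,\psi(e_-)\sin r_e\,\langle u_e,\nu\rangle+o(t).
\end{equation}
If both ends of a loop are moved, the two contributions add.

Now take distinct $e,e'\in E_v$, and put
\[
\rho=r_e+r_{e'},\qquad S=\sin r_e\,u_e+\sin r_{e'}\,u_{e'}.
\]
We have $0<\rho<\pi$ by \eqref{sum}, and we claim that $|S|\leq\sin\rho$.

If $v$ has valence three, let $e''$ be its third edge. Moving $f(v)$ cannot increase
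$Q_\kappa$, so \eqref{move} gives $S=-\sin r_{e''}\,u_{e''}$. As $r_{e''}=\pi-\rho$, we get
$|S|=\sin\rho$.

If $v$ has valence at least four, introduce a new vertex $v'$, joined to $v$ by a new
edge, and let $e$ and $e'$ start from $v'$ instead of $v$. Place $v'$ at distance $t>0$
from $f(v)$ in the direction $\nu$. This is again a carrier graph. Write $x=\psi(v)$,
define $h$ by $\Pi(h)=\rho$, and give $v'$ the weight
\[
x'=x\,\frac{\cosh(\kappa t-h)}{\cosh h}=x+O(t).
\]
By Lemma \ref{W}(b), the term of the new edge is
\[
x\,\Pi(h)+x'\,\Pi(\kappa t-h)=x\rho+x'(\pi-\rho)-\kappa tx\sin\rho+o(t).
\]
The term of the new vertex is $-\pi x'$. By Lemma \ref{W}(c) and \eqref{move}, the
terms of the old edges change in total by
\[
(x'-x)\rho+\kappa tx\langle S,\nu\rangle+o(t).
\]
Adding these three quantities, we see that $Q_\kappa$ changes by
$\kappa tx\big(\langle S,\nu\rangle-\sin\rho\big)+o(t)$. This cannot be positive for any $\nu$
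and any small $t$, which proves the claim.

If $\alpha\in[0,\pi]$ is the angle between $u_e$ and $u_{e'}$, then
\begin{align*}
|S|^2&=\sin^2r_e+\sin^2r_{e'}+2\sin r_e\sin r_{e'}\cos\alpha,\\
\sin^2\rho&=\sin^2r_e+\sin^2r_{e'}+2\sin r_e\sin r_{e'}\cos\rho .
\end{align*}
So the claim gives $\cos\alpha\leq\cos\rho$, and hence $\alpha\geq\rho$.
\end{proof}

We can now prove our criterion.

\begin{lem}\label{crit}
Let $G$ be a Schottky group. If $Q_1(X,\psi)<0$ for every weighted carrier graph,
then $G$ is classical.
\end{lem}

\begin{proof}
The hypothesis and Lemma \ref{exist} show that $\kappa<1$. Take the extremal graph
and lift the angles of Lemma \ref{angles} to $T$. For an oriented edge $e$ of $T$, let
$K_e$ be the open cap of points at infinity whose direction from $\tilde f(e_-)$ makes an
angle less than $r_e$ with $\tilde f(e)$. By Lemma \ref{angles}, the caps $K_e$ with $e\in E_v$ are
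disjoint.

Use the upper half space model, with $\tilde f(e_-)$ and $\tilde f(e_+)$ lying above the
origin at heights $1$ and $e^{-\ell_e}$ respectively. Then
\[
K_e=\{|z|<R\},\qquad K_{\bar e}=\{|z|>R'\}\cup\{\infty\},
\]
where $R=\tan(r_e/2)$ and $R'=e^{-\ell_e}\cot(r_{\bar e}/2)$. By \eqref{prod} we have
$R/R'=e^{(1-\kappa)\ell_e}>1$. So the sphere $|z|=\sqrt{RR'}$ bounds two closed balls
$D_e\subset K_e$ and $D_{\bar e}\subset K_{\bar e}$. This construction is symmetric in $e$
and $\bar e$, and it is equivariant under $G$.

The balls $D_e$ with $e\in E_v$ are disjoint. If $e'$ follows $e$ in a reduced path,
then $D_{e'}$ is disjoint from $D_{\bar e}$, and so $D_{e'}\subset D_e$. Thus the balls are
nested along every reduced path.

Lift a maximal tree of $X$ to a subtree $T_0$ of $T$. There are $2g$ oriented edges
which start in $T_0$ and leave it. They can be labelled $e_i,e_i'$ in such a way that
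$A_i(e_i)$ is the reverse of $e_i'$, where $A_1,\ldots,A_g$ is a free basis of $G$. Hence
$A_i$ takes the complement of $D_{e_i}$ onto the interior of $D_{e_i'}$.

It remains to see that these $2g$ balls are disjoint. Let $e,e'$ be two of the $2g$
edges. The reduced path which starts at $e_-$ and ends with $e'$ begins with an edge
$e''\neq e$. Then $D_{e'}\subseteq D_{e''}$, and $D_{e''}$ is disjoint from $D_e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $2\delta(G)\leq1$, Lemma \ref{PS} with $k=1$ gives the hypothesis of Lemma \ref{crit}.
\end{proof}

\section{Proof of other Theorems}

We shall twice use the following consequence of the triangle inequality. If
elements $\gamma_1,\gamma_2,\ldots$ of a discrete group $G$ freely generate a semigroup, then
\begin{equation}\label{semi}
\sum_ne^{-s\,d(o,\gamma_no)}\geq1\quad\Longrightarrow\quad\delta(G)\geq s,
\end{equation}
because the products of any given length contribute at least $1$ to the Poincar\'e
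series.

To complete statement (1) we need a theorem of Liu and Wang \cite{LW}, also
obtained by Hou \cite{H26a}: a finitely generated, torsion-free, non-elementary
discrete group of isometries of $\HH^N$ with $\delta<1$ is geometrically finite and
free. This is not used anywhere else in the paper.

\begin{tem}
Let $G$ be a finitely generated, torsion-free, non-elementary discrete group of
isometries of $\HH^N$ with $\delta(G)\leq1/2$. Then $G$ is a classical Schottky group.
\end{tem}

\begin{proof}
By the theorem just quoted, $G$ is free and geometrically finite. Suppose that
$P\in G$ is parabolic, and choose $\gamma\in G$ which does not commute with $P$. The
elements $P^n\gamma$ with $n\geq1$ freely generate a semigroup. As $P$ acts on a horosphere
by a Euclidean isometry, $d(o,P^n\gamma o)\leq2\log n+O(1)$. So the sum in \eqref{semi}
exceeds $1$ for some $s>1/2$, a contradiction. Thus $G$ has no parabolic elements, so
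it is convex cocompact and Theorem \ref{main} applies.
\end{proof}

We turn to statement (2). The examples have a generator $A$ which rotates much more
than it translates. The translates under $A$ of any circle separating its fixed
points are then very close together, and the other generators cannot fit between
them.

Fix $g\geq2$ and put $m=2g-2$. For a large integer $n$ let
\[
\omega=\frac{2\pi i}{n+i},\qquad \ell=\operatorname{Re}\omega=\frac{2\pi}{n^2+1},
\qquad\text{so that}\quad |\omega|^2=2\pi\ell .
\]
The lattice generated by $\omega$ and $2\pi i$ is the square lattice $\omega\ZZ[i]$. Choose
$\eps$ with
\begin{equation}\label{range}
20\,\ell\leq\eps\leq\frac{|\omega|}{10m},
\end{equation}
which is possible when $n$ is large. For $0\leq j<m$ let $p_j=e^{j\omega/m}$, and let
$\Delta_j$ be the closed disc with centre $p_j$ and radius $\eps$. We define $G_{n,\eps}$ to
be the group generated by
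\[
A(z)=e^\omega z\qquad\text{and}\qquad
B_j(z)=p_{2j-1}+\frac{\eps^2}{z-p_{2j-2}}\quad(1\leq j\leq g-1).
\]
The map $B_j$ takes the complement of $\Delta_{2j-2}$ onto the interior of $\Delta_{2j-1}$.

\begin{lem}\label{nonclassical}
For all large $n$ and all $\eps$ satisfying \eqref{range}, the group $G_{n,\eps}$ is a
Schottky group of genus $g$ which is not classical.
\end{lem}

\begin{proof}
The logarithm identifies $(\CC\setminus\{0\})/\langle A\rangle$ with the torus
$\CC/\omega\ZZ[i]$. It takes $\Delta_j$ into the disc with centre $j\omega/m$ and radius
$|\omega|/5m$. So the $\Delta_j$ project to disjoint embedded discs. The unit circle projects
to a simple closed curve, which can be moved off these discs by an isotopy. The
new curve lifts to a Jordan curve $J$ separating $0$ from $\infty$, and the annulus between
$J$ and $A(J)$ contains exactly one $\langle A\rangle$--translate of each $\Delta_j$. These
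translates are paired by elements of the form $A^aB_jA^b$. Hence $G_{n,\eps}$ is a
Schottky group, freely generated by $A,B_1,\ldots,B_{g-1}$.

Suppose that it is classical on some generating set. The translates of the $2g$
defining circles form an invariant family in which distinct circles are disjoint,
and any two limit points are separated by a member of this family. Let $C$ be a
member separating $0$ from $\infty$, and let $C_k=A^k(C)$ have centre $z_k$ and radius $R_k$.
These circles are disjoint, they all enclose $0$, and $R_{k+1}=e^\ell R_k$. So they are
nested, which means that
\[
|e^\omega-1|\,|z_k|=|z_{k+1}-z_k|<R_{k+1}-R_k=(e^\ell-1)R_k .
\]
In particular $|z_k|/R_k=O(\sqrt\ell)$. The signed distance $s_k(z)=R_k-|z-z_k|$ from a
point $z$ to $C_k$ satisfies
\[
0<s_{k+1}(z)-s_k(z)<2(e^\ell-1)R_k .
\]
It tends to $-|z|$ as $k\to-\infty$ and to $+\infty$ as $k\to+\infty$. If $|z-1|\leq1/10$ and
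$s_k(z)\leq1/10$, then for large $n$ we have $R_k\leq5/4$, and so
$s_{k+1}(z)-s_k(z)<3\ell$. We conclude that
\begin{equation}\label{dense}
\text{if $|z-1|\leq\tfrac1{10}$ and $0\leq t\leq\tfrac1{10}$, then
$t<s_k(z)<t+3\ell$ for some $k$.}
\end{equation}

Apply this with $z=p_0=1$ and $t=\eps$. We obtain a circle $C_k$ whose distance from
$p_0$ lies between $\eps$ and $2\eps$. As it encloses $0$, it also has a point at distance
more than $1$ from $p_0$. Therefore the circle $C'=B_1(C_k)$ lies in $\Delta_1$, has a point
at distance at least $\eps/2$ from $p_1$, and has another at distance less than $\eps^2$ from
$p_1$. Its diameter is thus at least $\eps/2-\eps^2>6\ell$.

Now apply \eqref{dense} to the centre of $C'$, with $t=0$. This shows that some $C_{k'}$ has a
point strictly inside $C'$. But $C_{k'}$ encloses $0$, so it also has a point outside
$\Delta_1$. Hence $C_{k'}$ crosses $C'$, although both belong to our family. This is a
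contradiction.
\end{proof}

\begin{tem}\label{sharp}
For every $g\geq2$ and every $d\in(1/2,1)$ there is a nonclassical Schottky group of
genus $g$ in $PSL(2,\CC)$ whose limit set has Hausdorff dimension $d$.
\end{tem}

\begin{proof}
Fix $s\in(1/2,1)$. We show that, once $n$ is large,
\[
\delta(G_{n,\eps})\leq s\ \text{ if }\eps=20\,\ell,\qquad\qquad
\delta(G_{n,\eps})\geq s\ \text{ if }\eps=|\omega|/10m .
\]
The dimension is a continuous function on Schottky space \cite{AR}. So we can apply
these two estimates with $s=d$, and the theorem follows from Lemma
\ref{nonclassical} and the intermediate value theorem. Below, $c$ denotes various
positive constants which depend only on $g$ and $s$.

For the first estimate, let $b$ be one of the maps $B_1^{\pm1},\ldots,B_{g-1}^{\pm1}$, and let
$p=p_{j'}$ be its pole. Call the restriction $\phi$ of $bA^k$ to $\Delta_j$ \emph{admissible}
unless $k=0$ and $j=j'$. An admissible map takes $\Delta_j$ into one of the discs
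$\Delta_0,\ldots,\Delta_{m-1}$.

Each limit point is given by an infinite reduced word in the generators. Apart
from the countably many images of $0$ and $\infty$, this word has the form
$A^{k_0}b_1A^{k_1}b_2\cdots$. The point then lies in $A^{k_0}(\Lambda')$, where $\Lambda'$ is the
set of points which, for every $l$, lie in the image of a composition of $l$
admissible maps. The diameter of such an image is at most $2\eps$ times the product of
the numbers $\sup|\phi'|$ for the maps composed. So $\Lambda'$ has zero $s$--dimensional
measure, and $\delta(G_{n,\eps})\leq s$, provided that
\begin{equation}\label{ifs}
\sum_{\phi\text{ admissible}}\sup|\phi'|^s<1 .
\end{equation}

On the cylinder $Z=\CC/2\pi i\ZZ$ let $\sigma(v)=|2\sinh(v/2)|^{-2}$. Where
$|\operatorname{Re}v|\leq1$ this is comparable to $|v|^{-2}$, with $|v|$ the distance to $0$ in
$Z$, and elsewhere it is comparable to $e^{-|\operatorname{Re}v|}$. Hence $\sigma^s$ is
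integrable on $Z$. If $z\in\Delta_j$ and $v=\log(A^k(z)/p)$, then
\[
|\phi'(z)|=\frac{\eps^2|e^{k\omega}|}{|e^{k\omega}z-p|^2}
=\frac{\eps^2\sigma(v)}{|z|\,|p|}\leq2\eps^2\sigma(v).
\]
The point $v$ lies in the disc $U_k\subset Z$ with centre $k\omega+(j-j')\omega/m$ and radius
$|\omega|/2m$. For admissible $\phi$ this centre is at distance at least $|\omega|/m$ from $0$, so
$\sigma$ varies by a bounded factor on $U_k$. For fixed $b$ and $j$ the discs $U_k$ have
disjoint interiors, because their centres are distinct points of a translate of
$\omega\ZZ[i]/2\pi i\ZZ$. Therefore the sum in \eqref{ifs} is at most
\[
c\,\eps^{2s}|\omega|^{-2}\int_Z\sigma^s\leq c\,\eps^{2s}/\ell .
\]
When $\eps=20\,\ell$ this is at most $c\,\ell^{2s-1}$, which tends to $0$ as $n\to\infty$.

For the second estimate, let $o$ be the point of the upper half space at height $\eps$
above $p_0$. Then $B_1o$ is at height $\eps$ above $p_1$, and $|p_1-p_0|\leq c\,\eps$, so
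$d(o,B_1o)\leq c$. For $1\leq k\leq1/\ell$ the point $A^ko$ is at height $e^{k\ell}\eps$ above
$e^{k\omega}$, so $d(o,A^ko)\leq2\log(1/\eps)+c$. The elements $A^kB_1$ with $k\geq1$ freely
generate a semigroup, and
\[
\sum_{1\leq k\leq1/\ell}e^{-s\,d(o,A^kB_1o)}\geq c\,\eps^{2s}/\ell\geq c\,\ell^{s-1}.
\]
This tends to infinity as $n\to\infty$, so \eqref{semi} applies.
\end{proof}

These groups remain nonclassical when they act on $\HH^N$ with $N>3$. Indeed, each
ball of a classical system would contain limit points in its interior, so the system
would meet the invariant $2$--sphere in a classical system of discs. Thus the
constant in Theorem \ref{main} cannot be increased for any $g\geq2$ and $N\geq3$.

For $N=2$ no bound on the dimension is needed. This is a special case of our last
result, statement (3), in which arc length takes the place of the
Patterson--Sullivan measure.

\begin{tem}
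Let $G$ be a Schottky group of isometries of $\HH^N$. Suppose that there are an
isomorphism of $G$ onto a Fuchsian Schottky group $G_0$ and a $1$--Lipschitz map
$\Phi\colon\HH^N\to\HH^2$ which is equivariant with respect to it. Then $G$ is classical.
\end{tem}

\begin{proof}
Let $X$ be any carrier graph for $G$. For a vertex $v$ of $T$ put $y_v=\Phi(\tilde f(v))$, and
let $m_v$ be the visual measure on $\partial\HH^2$ seen from $y_v$, of total mass $2\pi$. The
ordinary set $\Omega\subset\partial\HH^2$ of $G_0$ has full measure, and $G_0$ acts on it freely and
properly discontinuously. Divide a Borel fundamental set for this action into
pieces of positive measure, one for each vertex of $X$. Their translates give an
equivariant partition of $\Omega$ into sets $\Omega_v$ indexed by the vertices of $T$.

For an oriented edge $e$ from $v$ to $w$, let $\Omega_e$ be the union of the sets indexed by
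the vertices on the same side of $e$ as $w$, and put $\rho_e=m_v(\Omega_e)/2$. These angles are
invariant under $G$ and lie in $(0,\pi)$, and
\[
\sum_{e\in E_v}\rho_e=\pi-\tfrac12m_v(\Omega_v)<\pi .
\]

Let $t=d(y_v,y_w)$, so that $t\leq\ell_e$. The density $dm_w/dm_v$ is a non-increasing
function of the angle at $y_v$ from the direction of $y_w$. So among all sets of
$m_v$--measure $2\rho_e$, the arc centred on that direction has the greatest
$m_w$--measure. This greatest measure is $2\rho'$, where $\tan(\rho'/2)=e^t\tan(\rho_e/2)$. (If
$t=0$, any direction will do.) As $\Omega_{\bar e}=\Omega\setminus\Omega_e$, we get
$\rho_{\bar e}\geq\pi-\rho'$, and hence
\[
\tan\frac{\rho_e}2\,\tan\frac{\rho_{\bar e}}2\geq e^{-t}\geq e^{-\ell_e}.
\]
By Lemma \ref{dual} we have $Q_1(X,\psi)<0$ for every weight $\psi$, and so $G$ is
classical by Lemma \ref{crit}.
\end{proof}

\end{document}
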